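\documentclass[reqno, 11pt, a4paper]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amssymb}
\usepackage{mathrsfs}
\usepackage[colorlinks=true,citecolor=blue,urlcolor=blue,linkcolor=blue]{hyperref}

\newcommand*{\bC}{\mathbb{C}}
\newcommand*{\bP}{\mathbb{P}}
\newcommand*{\bQ}{\mathbb{Q}}
\newcommand*{\bR}{\mathbb{R}}
\newcommand*{\bZ}{\mathbb{Z}}
\newcommand*{\sA}{\mathscr{A}}
\newcommand*{\sB}{\mathscr{B}}
\newcommand*{\sC}{\mathscr{C}}
\newcommand*{\sF}{\mathscr{F}}
\newcommand*{\sG}{\mathscr{G}}
\newcommand*{\sK}{\mathscr{K}}
\newcommand*{\cO}{\mathcal{O}}
\newcommand*{\cT}{\mathcal{T}}
\newcommand*{\fg}{\mathfrak{g}}
\newcommand*{\fh}{\mathfrak{h}}
\newcommand*{\op}{\mathrm{op}}
\newcommand*{\sExt}{\mathcal{E}xt}
\newcommand*{\sEnd}{\mathcal{E}nd}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\ch}{ch}
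\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\SH}{SH}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\td}{td}

\begin{document}

\title{Lefschetz decompositions of hyper-Kähler motives}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a projective hyper-Kähler manifold of Picard number at least $3$, in any deformation class for which the SYZ conjecture holds. We prove that the Chow motive of $X$ has a Chow-Künneth decomposition and satisfies the hard Lefschetz theorem. If the Picard number is not maximal, the whole Néron-Severi Lie algebra acts on the motive. The proof uses no model of the deformation class, and $X$ itself need not have a Lagrangian fibration.
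\end{abstract}
\maketitle

\section*{Introduction}

\noindent Let $X$ be a complex projective hyper-Kähler manifold of dimension $2n$ and Picard number $\rho$, with Beauville-Bogomolov form $q$. Beauville \cite{Bea07} proposed that cycles on $X$ should behave like cycles on an abelian variety. For Hilbert schemes of a $K3$ surface, Yin \cite{Yin15} derived one such prediction, the Beauville-Voisin conjecture, from the finite-dimensionality of the surface. That hypothesis is still open. Oberdieck \cite{Obe21} later showed that Lefschetz operators can take its place: on these Hilbert schemes they lift to correspondences, with all their relations.

For a subspace $N \subset \NS(X)_\bQ$ containing an ample class, let $\fg_N$ be the graded Lie algebra of operators on $H^*(X, \bQ)$ generated by the cup products $e_x$ with classes $x \in N$ and by their dual Lefschetz operators. A \emph{lift} of $\fg_N$ is a homomorphism of Lie algebras $\fg_N \to \CH(X \times X)$ which induces the given action on cohomology, sends elements of degree $2d$ to $\CH^{2n + d}(X \times X)$, and sends $e_x$ to $\Delta_*x$. Oberdieck's theorem suggests the following.

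\subsection*{Conjecture~1} --- \textit{The Néron-Severi Lie algebra $\fg_{\NS(X)}$ has a lift.}

\medskip
Besides Hilbert schemes, this is known for Fano varieties of lines on cubic fourfolds \cite{Kre22}. Both proofs rest on explicit geometry. The conjecture implies the Lefschetz standard conjecture for $X$, proved for $K3^{[n]}$-type in \cite{CM13}, and Murre's conjecture that $X$ has a Chow-Künneth decomposition.

We approach Conjecture~1 for all deformation classes at once. The only input about the class is the SYZ conjecture, in the following form.

\subsection*{Conjecture~2} --- \textit{On a projective hyper-Kähler manifold of dimension $2n$, every non-trivial nef line bundle with $q = 0$ has a power which defines a Lagrangian fibration over $\bP^n$.}

\medskip
This is a theorem for the four known deformation classes (see \cite{MO22} and the references there). A proof in general has been announced in \cite{OAI26}. Granting it, the first assumption below can be dropped; we make no other use of \cite{OAI26}.

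\subsection*{Theorem} --- \textit{Assume Conjecture~2 for the deformation class of $X$. Let $N \subset \NS(X)_\bQ$ be a subspace which contains an ample class, with $\dim N \leq b_2(X) - 3$. If $\dim N \geq 3$, or if $N$ is a plane without non-zero isotropic vectors, then $\fg_N$ has a lift. In particular, Conjecture~1 holds whenever $3 \leq \rho < h^{1,1}(X)$.}

\medskip
When $\rho \geq 3$, every ample class lies in an anisotropic plane. The eigenspaces of the lifted grading operator then give the analogue of the theorems of Deninger-Murre \cite{DM91} and Künnemann \cite{Kun93} on abelian varieties.

\subsection*{Corollary} --- \textit{Assume Conjecture~2 for the deformation class of $X$. Suppose that $\rho \geq 3$, or that $b_2(X) \geq 5$ and $\NS(X)$ is anisotropic of rank $2$. Then for every ample class $x$ there is a Chow-Künneth decomposition $\fh(X) = \bigoplus_{i = 0}^{4n} \fh^i(X)$ such that}
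\begin{equation*}
x^{2n - i} \colon \fh^i(X) \xrightarrow{\ \sim\ } \fh^{4n - i}(X)(2n - i) \quad \textit{for } 0 \leq i \leq 2n.
\end{equation*}

The correspondences come from Fourier transforms. We specialize $X$ to a variety with two Lagrangian fibrations. Little is known about their singular fibers, so we construct the transforms only outside codimension~$2$. We then show that after a noncommutative deformation which destroys the fibration, their kernels extend to the whole variety. Composing them, we represent an arithmetic subgroup of $\SO(2, \dim N)$ by correspondences which deform back to $X$. Langton's method and the Bogomolov inequality show that the relations of this group hold in the Chow ring up to a finite ambiguity. Finally, the units of a real quadratic field turn group relations into Lie algebra relations.

Several ideas are borrowed. Kernels were deformed to a generic non-projective fiber by Huybrechts, Macrì and Stellari \cite{HMS09}, and Huybrechts \cite{Huy10} applied this to Chow groups of $K3$ surfaces. Two transverse fibrations are used by Hartlieb and Shah \cite{HS26} to produce equivalences for $K3^{[n]}$- and OG10-type. Fourier transforms across singular fibers and their motivic use go back to Arinkin \cite{Ari13} and Maulik, Shen and Yin \cite{MSY25}.

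The method does not reach Picard number~$1$, and it says nothing about finite-dimensionality; see Section~\ref{sec:final}.

\subsection*{Notation and conventions} --- Chow groups and motives have $\bQ$-coefficients. We take $n \geq 2$, the case of surfaces being elementary. A perfect complex $K$ on $X \times X$ defines the correspondence $\ch(K)\sqrt{\td}$, whose action on cohomology is written $\Phi_K$. We denote by $\Aut_0(X)$ the finite group of automorphisms which act trivially on $H^2$, and by $\sigma$ the symplectic form.

\section{Preliminaries}

\subsection{The Lie algebra} \label{sec:llv} --- We refer to \cite{LL97, Ver96, Tae23}. Let $\widetilde{H} = \bQ\alpha \oplus H^2(X, \bQ) \oplus \bQ\beta$, where $\alpha, \beta$ are isotropic, orthogonal to $H^2$, and $q(\alpha, \beta) = -1$. All Lefschetz operators together generate $\fg = \mathfrak{so}(\widetilde{H})$. Here $e_x$ sends $\alpha$ to $x$ and $y \in H^2$ to $q(x, y)\beta$. The grading operator is denoted by $h$. We have $\fg_N = \mathfrak{so}(\widetilde{N})$ with $\widetilde{N} = \bQ\alpha \oplus N \oplus \bQ\beta$.

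The subring $\SH \subset H^*(X, \bQ)$ generated by $H^2$ is the harmonic part of $\Sym^n \widetilde{H}$. It is an irreducible $\fg$-module and occurs once in $H^*(X, \bQ)$. An isotropic vector $v$ gives an element $v^n \in \SH$, and $\beta^n$ is proportional to the class of a point.

The Hochschild cohomology group
\begin{equation*}
\HH^2(X) = H^0(\wedge^2T_X) \oplus H^1(T_X) \oplus H^2(\cO_X)
\end{equation*}
acts on $\HH_*(X) \simeq H^*(X, \bC)$. This identifies it with the space of operators $\xi_x = \bar{\sigma} \wedge x \in \fg_\bC$, where $x \in \bC\alpha \oplus H^{1,1} \oplus \bC\beta$. The summand $H^1(T_X)$ corresponds to $x \in H^{1,1}$. These operators and their complex conjugates generate $\fg_\bC$.

From now on $X$ and $N$ are as in the theorem.

\subsection{Lemma} \label{lem:special} --- {\it There is a smooth projective family over an irreducible base, versal for the deformations in which $N$ stays algebraic, which contains $X$ and a member $Y$ with the following properties. We have $\NS(Y)_\bQ = N \oplus \bQ w$ with $w \perp N$. There are two Lagrangian fibrations $Y \to \bP^n$, with classes $f$ and $f'$, such that $q(f, f')$, $q(f, w)$ and $q(f', w)$ are non-zero. For each of them,
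\begin{equation} \label{eq:star}
\textit{a line bundle which is ample on the general fiber is relatively ample.}
\end{equation}}

\begin{proof}
Put $\Lambda = H^2(X, \bZ)$. By \cite{AV15, AV20} there is a $c > 0$ such that, throughout the deformation class, the walls of the Kähler chambers are orthogonal to integral $(1,1)$-classes $\delta$ with $-c \leq q(\delta) < 0$. Call a class $\delta \in \Lambda$ satisfying these inequalities \emph{short}. Let $d$ be the index of $(N \cap \Lambda) \oplus (N^\perp \cap \Lambda)$ in $\Lambda$.

The space $N^\perp$ is indefinite of dimension at least $3$, and $b_2 \geq 5$. By Meyer's theorem and the density of rational points on a quadric, there are $x_0 \in N$ and a primitive $w_0 \in N^\perp \cap \Lambda$ with $q(x_0) = -q(w_0) > 0$. Choose $m > 0$ with $mx_0 \in \Lambda$, and a prime $p$ at which $N$ and $N^\perp$ are isotropic. The group $\SO(N)(\bZ[1/p])$ is dense in the identity component of $\SO(N)(\bR)$, by strong approximation or, for a plane, by the unit theorem. So the orbit of $\pm x_0$ contains an ample class $x$ which is orthogonal to no $y \in N \cap \Lambda$ with $0 < -q(y) \leq cd^2m^2$. By strong approximation again, the $\SO(N^\perp)(\bZ[1/p])$-orbit of $w_0$ has unbounded denominators. Hence for arbitrarily large powers $t$ of $p$ there is a primitive $w \in N^\perp \cap \Lambda$ with $q(w) = -t^2q(x)$. For large $t$, the isotropic classes $f = tx + w$ and $f' = tx - w$ lie in $m^{-1}\Lambda$.

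Let $\delta = rx + y + kw$ be short, with $y \in N \cap x^\perp$. Then $dk \in \bZ$, the denominator of $r$ is bounded independently of $t$, and
\begin{equation*}
q(\delta) = q(x)(r^2 - k^2t^2) + q(y), \qquad q(\delta, f)\,q(\delta, f') = t^2q(x)^2(r^2 - k^2t^2).
\end{equation*}
If $r^2 < k^2t^2$, then $k^2t^2 - r^2$ is at least a fixed multiple of $t$, which is impossible for $t$ large. If $r^2 = k^2t^2$, then $dmy \in \Lambda$ and $q(y) = q(\delta)$, against the choice of $x$. So $q(\delta, f)$ and $q(\delta, f')$ are non-zero and of the same sign.

Take a very general period orthogonal to $N \oplus \bQ w$. We have just seen that $x$ lies in the interior of a chamber, with $f$ and $f'$ in its closure. By the Torelli theorem \cite{Mar11}, the marked deformations of $X$ on which $N$ is algebraic and $x$ is ample are parametrized by the complement of a locally finite union of hyperplanes in a connected period domain. Our period belongs to this complement. This gives the family and $Y$. The classes $f$ and $f'$ are nef on $Y$, and Conjecture~2 gives the fibrations.

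A class $z$ which is ample on the general fiber for $f$ has $q(z, f) > 0$. Rescale $f$ to be integral. If a positive class $z'$ is orthogonal to a short $\delta \in \NS(Y)$, then $\delta - q(\delta, f)z'/q(z', f)$ lies in $f^\perp$ and has non-positive square. As $|q(\delta, f)| \geq 1$, this gives $q(z') \leq c\,q(z', f)^2$. For $j \gg 0$ the segment from the ample class $x + jf$ to $z + jf$ therefore meets no wall, and $z + jf$ is ample. The same applies to $f'$.
\end{proof}

\subsection{Noncommutative deformations} \label{sec:nc} --- Let $R$ be a complete noetherian local $\bC$-algebra with residue field $\bC$. A \emph{deformation} of a smooth variety $V$ over $R$ is a flat and complete $R$-algebroid $\sA$ with reduction $\cO_V$ \cite{KS12, Yek15}. Locally it is a sheaf of algebras. We use coherent modules, duality and convolution of kernels as in \cite{KS12}. If $R$ is regular, coherent modules are perfect. For projective $V$ the Zariski and the classical topology give the same theory, by GAGA.

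A hyper-Kähler manifold $Y$ has $\HH^1(Y) = 0$, and its deformations are unobstructed by formality and the Tian-Todorov argument \cite{Yek15, BK98}. So there is a universal deformation over a smooth formal scheme $\Def(Y)$ with tangent space $\HH^2(Y)$.

Periodic cyclic homology does not change under deformation \cite{Goo85}. Its Hodge filtration thus attaches to $\sA$ a filtration $F(\sA)$ of $H^*(Y, \bC) \otimes R$ by direct summands, lifting the filtration by the difference of the two Hodge degrees. We use three standard properties \cite{Get93, Pri24}.
\begin{itemize}
\item[(P1)] The derivative of $F(\sA)$ in a direction $\xi \in \HH^2(Y)$ is the action of $\xi$.
\item[(P2)] For an ordinary deformation, the smallest step of $F(\sA)$ is the line $\sigma^n$, transported by the Gauss-Manin connection.
\item[(P3)] If $K$ lifts to a perfect complex over $\sB^\op \boxtimes \sA$, then $\Phi_K$ maps $F(\sB)$ to $F(\sA)$.
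\end{itemize}
The last one holds because the Chern character of the lift lies in negative cyclic homology.

We also need to pass to generic points. Suppose that over $R/I$ the deformation is the completion of an ordinary projective family. By Grothendieck's existence and comparison theorems, applied to the obstruction theory, $\sA/I^m$ and its perfect complexes are algebraic over $R/I^m$. They can therefore be pulled back along any homomorphism $R \to k[[u]]$ which maps $I$ into $(u)$. Our fields $k$ will be algebraically closed of the cardinality of $\bC$, and we identify them with $\bC$.

The next lemma is of a familiar kind; compare \cite{Tod09, ABP13}.

\subsection{Lemma} \label{lem:transport} --- \textit{Let $\cT$ be a coherent sheaf on $V \times V$, with support proper over both factors, which defines an autoequivalence of $D^b(V)$. For every deformation $\sA$ of $V$ there are a deformation $\sB$ and an $R$-flat $\sB^\op \boxtimes \sA$-module lifting $\cT$, compatibly with base change. To first order, $\sB$ and $\sA$ correspond under the automorphism of $\HH^2(V)$ induced by $\cT$.}

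\begin{proof}
For an affine open $j \colon O \to V$, the transform $M_O$ of $j_*\cO_O$ is a quasi-coherent sheaf. For $O' \subset O$ we have $R\Hom(M_O, M_{O'}) = \Gamma(O', \cO)$, in degree $0$. By obstruction theory \cite{Low05}, $M_O$ has a flat lift to $\sA$, unique up to isomorphism, and the homomorphisms between such lifts form a flat deformation of $\Gamma(O', \cO)$. These homomorphisms define $\sB$, and the lifts glue to the required bimodule. The existence of this bimodule to first order means that the classes of $\sA$ and $\sB$ have the same image in $\Ext^2(\cT, \cT)$, which is the last assertion.
\end{proof}

The next two statements are the source of all our relations in the Chow ring. They apply to any projective hyper-Kähler manifold $V$ of dimension $2n$. Slopes on $V \times V$ refer to a polarization $H \boxtimes H$.

\subsection{Lemma} \label{lem:graphs} --- \textit{Let $F \neq 0$ be a coherent sheaf on $V \times V$ such that $\Phi_F$ commutes with $\fg$. Then $F$ has dimension $2n$ and slope $0$, and every $2n$-dimensional component of its support is the graph of an element of $\Aut_0(V)$.}

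\begin{proof}
As $\Phi_F$ commutes with $h$, the class $\ch(F)\sqrt{\td}$ lies in $H^{4n}$. Its leading term is the class of the effective cycle $\sum m_iZ_i$ of $F$. This gives the dimension and the slope.

Commutation with $e_x$ says that $(x_1 - x_2)\sum m_i[Z_i] = 0$ for all $x \in H^2(V, \bC)$, where the indices denote the two pull-backs. Take $x = \sigma$, and multiply by $\bar{\sigma}_1 - \bar{\sigma}_2$ and a power of a Kähler class. Positivity shows that $\sigma_1 = \sigma_2$ on each $Z_i$.

Next take a Ricci-flat Kähler form $\omega$ and put $s_a(i) = \int_{Z_i}\omega_1^{2n - a}\omega_2^a$. The sum $\sum m_is_a(i)$ does not depend on $a$. If $Z_i$ does not dominate the first factor, then $s_a(i) \geq s_0(i) = 0$, strictly for some $a$. If it does, then $Z_i$ is generically the graph of a local symplectomorphism, which preserves $\omega^{2n}$. The inequality of arithmetic and geometric means gives $s_a(i) \geq s_0(i)$, with equality for $a = 1$ only if this local map is an isometry. So every $Z_i$ contains the graph of a local holomorphic isometry. Since $V$ is complete, real analytic and simply connected, this isometry extends to an automorphism. It fixes $\sigma$ and every Kähler class, so it lies in $\Aut_0(V)$.
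\end{proof}

Call $\xi \in \HH^2(V)$ \emph{general} if every algebraic correspondence which commutes with $\xi$ on cohomology commutes with all of $\HH^2(V)$, and hence with $\fg$. This excludes countably many proper subspaces.

\subsection{Proposition} \label{prop:rigid} --- \textit{Let $\sA$ be a deformation of $V$ over $\bC[[u]]$ with general first-order class. Let $\sG \neq 0$ be a coherent $\sA^\op \boxtimes \sA$-module without $u$-torsion. Then the support of $\sG/u$ contains the graph of an element of $\Aut_0(V)$, and the class of $\sG/u$ in $K_0(V \times V)$ is a sum of structure sheaves of such graphs.}

\begin{proof}
By (P1) and (P3), if a sheaf $F$ lifts flatly modulo $u^2$, then $\Phi_F$ commutes with $\fg$. In particular Lemma~\ref{lem:graphs} applies to $\sG/u$.

We first make $\sG/u$ pure and slope semistable. Put $\sG_0 = \sG$. Let $B_i \subset \sG_i/u$ be the largest subsheaf of dimension $< 2n$ if this is non-zero, and the maximal destabilizing subsheaf otherwise. Let $Q_i$ be the quotient, and $\sG_{i + 1}$ the kernel of $\sG_i \to Q_i$. Then $\sG_{i + 1}/u$ is an extension of $B_i$ by $Q_i$, so its class and support are those of $\sG/u$. Suppose that the process does not stop. As in the proof of Langton's theorem (\cite{HL10}, Theorem~2.B.1), the maps $Q_i \to Q_{i + 1}$ are eventually injective and bijective in codimension $1$. These pure sheaves then lie in a common reflexive hull, so the maps are eventually isomorphisms. For such $i$, the module $\sG_i/\sG_{i + 2}$ is a flat lift of $Q_i$ modulo $u^2$. Hence $\Phi_{Q_i}$ and $\Phi_{B_i}$ commute with $\fg$. By Lemma~\ref{lem:graphs}, $B_i$ has dimension $2n$ and slope $0$, a contradiction.

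So we may filter $\sG/u$ by pure slope stable sheaves $F$ of slope $0$, supported on unions of graphs. Distinct graphs meet in codimension at least $2$, because fixed loci are symplectic. By stability each $F$ is supported on a single graph, with ideal $I$. Let $F' \subset F$ be the saturated subsheaf killed by $I$. The graded pieces of the filtration of $F$ by the kernels of the powers of $I$ embed in the sheaves $F' \otimes \Sym^jT_V$. Since $T_V$ is polystable of slope $0$, their slopes are at most $\mu_{\max}(F')$. If $F' \neq F$, this number is negative, which is impossible.

The stable factors are thus torsion-free sheaves $E_j$ of degree $0$ on the graphs of automorphisms $g_j$. The class $\sum g_{j*}\ch(E_j) = \Phi_{\sG/u}(1)$ lies in $H^0$. The Bogomolov inequality and the Hodge index theorem give $\ch_2(E_j)H^{2n - 2} \leq 0$, so equality holds for all $j$. Then $E_j^{\vee\vee}$ is a flat unitary bundle \cite{BS94}, and hence equal to $\cO_V$. So $E_j$ is the ideal of a subscheme $W_j$, and $\sum g_{j*}\ch(\cO_{W_j}) = 0$. The leading term of this sum is effective, so all $W_j$ are empty.
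\end{proof}

\subsection{Kernels} \label{sec:kernels} --- Let $Y$ be as in Lemma~\ref{lem:special}. For $0 \neq \xi \in \HH^2(Y)$, let $D_\xi$ be the completion of the blow-up of $\Def(Y)$ at the point $[\xi]$ of the exceptional divisor. We write $D_\xi = \Spf R$ with $R = R_0[[s]]$, where $s = 0$ is the exceptional divisor. The universal deformation $\sA$ is trivial modulo $s$. Modulo $s^2$ it is given by a \emph{tautological class} in $\HH^2(Y) \otimes R_0$, which reduces to $\xi$ and lies in no proper subspace defined over $\bC$.

A \emph{kernel from $\xi'$ to $\xi$} is a pair $(\psi, \sK)$. Here $\psi \colon D_\xi \to D_{\xi'}$ is an isomorphism whose composite with $D_{\xi'} \to \Def(Y)$ is given modulo $s^2$ by a linear automorphism $\ell$ of $\HH^2(Y)$, and $\sK$ is a perfect complex over $\psi^*\sA^\op \boxtimes \sA$. Kernels can be composed, and have adjoints $\sK^\dagger$. Let $\Phi$ be the operator defined by the reduction of $\sK$ to $Y \times Y$. By (P1) and (P3),
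\begin{equation} \label{eq:inter}
\Phi \circ \ell(\zeta) = \zeta \circ \Phi \quad \text{for all } \zeta \in \HH^2(Y).
\end{equation}

A perfect complex is \emph{torsion} if its identity is killed by a non-zero element of $R$. We call a kernel \emph{invertible} if the adjunction maps between the diagonal and $\sK^\dagger \circ \sK$ and $\sK \circ \sK^\dagger$ have torsion cones. An invertible kernel has \emph{type} $\gamma \in \SO(\widetilde{H})$ if $\Phi \circ y = (\gamma y\gamma^{-1}) \circ \Phi$ for all $y \in \fg$ and $\Phi|_{\SH} \neq 0$. Composition multiplies types and the adjoint inverts them. By Lemma~\ref{lem:transport}, a line bundle of class $x$ gives kernels of type $\exp(e_x)$ to every $\xi$.

Let $\per \colon \Def(Y) \to \bP(\SH_\bC)$ be the $\fg$-equivariant projection of the smallest step of $F(\sA)$. It is a closed immersion by (P1). For a kernel of type $\gamma$, the operator $\Phi$ commutes with this projection, and it acts on $\SH$ as a non-zero multiple of $\gamma$ by Schur's lemma. So (P3) gives
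\begin{equation} \label{eq:per}
\per \circ\, \psi = \gamma^{-1} \circ \per.
\end{equation}
In particular, $\psi$ is determined by $\gamma$.

\section{Fourier transforms}

\noindent In this section $\pi \colon Y \to B = \bP^n$ is one of the two fibrations of Lemma~\ref{lem:special}, with class $f$, and $H$ is an ample line bundle on $Y$.

\subsection{Proposition} \label{prop:fourier} --- \textit{There are a vector $v \in f + \bQ\beta$ and an automorphism $\tau$ of $\fg$, which respects the Hodge structure and carries the stabilizer of $\bQ\beta$ to that of $\bQ v$, with the following property. For every $\xi = \xi_x$ with $q(x, f) \neq 0$ and $q(x, v) \neq 0$, there is an invertible kernel from $\tau^{-1}(\xi)$ to $\xi$ such that $\Phi \circ y = \tau(y) \circ \Phi$ for $y \in \fg$, and $\Phi(\SH) = \SH$.}

\subsection{Sheaves on the fibers} \label{sec:sheaves} --- The map $\pi$ is flat, and $R^i\pi_*\cO_Y \simeq \Omega^i_B$ \cite{Mat05}. A $1$-form on an open subset of $B$ defines through $\sigma$ a vertical vector field, and the flows of these fields commute. Contraction with $c_1(H)$ gives a non-zero map $\Omega^1_B \to R^1\pi_*\cO_Y$. The bundles $\Omega^i_B$ are simple, so this map induces an isomorphism of algebras $\Omega^\bullet_B \simeq R^\bullet\pi_*\cO_Y$.

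By \eqref{eq:star}, a vertical divisor has degree $0$ on all vertical curves. So the preimage of a prime divisor of $B$ is irreducible. It is also reduced, by the theorem of Kim, Oguiso and Shinder that a Lagrangian fibration of a hyper-Kähler manifold over $\bP^n$ has no multiple fibers in codimension $1$ (\cite{KOS26}, Section~3).

The generic fiber of $\pi$ is a torsor under an abelian variety $P$, polarized by $\phi_H \colon P \to P^\vee$. For a suitable integer $k > 0$ there is a line bundle on $P^\vee$ which induces $-k\phi_H^{-1}$. Its Fourier transform is, up to shift, a simple semi-homogeneous bundle $W$ on $P$ with $\chi(W) = 1$ and $c_1(W)/\mathrm{rk}(W) = H/k$. Over a dense open set $B_0 \subset B$, each point $y$ identifies its fiber with a fiber of $P$, and so gives a sheaf $W_y$ on $Y$. These sheaves are Gieseker stable \cite{Muk78}, and $\Ext^*(W_y, W_{y'}) = 0$ for $y \neq y'$. Their Mukai vector is a multiple of $f^n\exp(H/k)$, hence of $v^n$, where
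\begin{equation*}
v = f + k^{-1}q(H, f)\beta.
\end{equation*}

As $\chi = 1$, the moduli space of stable sheaves on $Y$ with these invariants is fine and projective. Let $M$ be the closure in it of the set of the $W_y$. A simple sheaf supported on a fiber is supported on it as a scheme, and there is a morphism $M \to B$.

Let $B^\circ \subset B$ be an open set with complement of codimension at least $2$, such that for $b \in B^\circ$ the fiber $Y_b$ is reduced, $\dim M_b = n$, and some $n - 1$ of the vertical vector fields are independent at every point of $Y_b$. The last condition holds at the general point of any divisor of $B$: apply generic smoothness to $n - 1$ functions which are coordinates on that divisor.

\subsection{Lemma} \label{lem:fibers} --- {\it Let $b \in B^\circ$, $Z = Y_b$ and $E \in M_b$.
\begin{enumerate}
\item[(a)] The set of $E' \in M_b$ with $\Ext^*_Y(E, E') \neq 0$ has dimension at most $1$.
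\item[(b)] For $L \in \Pic^0(Z)$ we have $h^0(E \otimes L) = 1$, and $h^i(E \otimes L) = 0$ for $i > 0$.
\item[(c)] The sheaf $E$ is generated by the images of the maps $L^{-1} \to E$ with $L \in \Pic^0(Z)$.
\end{enumerate}}

\begin{proof}
Let $G \subset \Aut(Z)$ be the Zariski closure of the group of flows. It is connected and commutative. Its maximal connected affine subgroup has a fixed point, so its abelian quotient has dimension $d \geq n - 1$. Put $L_g = g^*H \otimes H^{-1}$. The flows act trivially on $R^1\pi_*\cO_Y$, so $g \mapsto L_g$ is a homomorphism $G \to \Pic^0(Z)$. It is surjective by Section~\ref{sec:sheaves}. For $g \in G$ and $E, E' \in M_b$ we have
\begin{equation} \label{eq:homog}
(g^k)^*E \simeq E \otimes L_g \quad \text{and} \quad g^*\sExt^j_Y(E, E') \simeq \sExt^j_Y(E, E').
\end{equation}
Indeed, it suffices to treat flows, which are defined on a neighborhood of $Z$. The first formula holds on smooth fibers, hence on $M_b$ since the moduli space is separated. It implies the second, as every flow is a $k$-th power. In the same way $G$ preserves $M_b$.

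All the properties in question are constructible, so we may spread out and specialize to $\overline{\mathbb{F}}_p$ for a large prime $p$. There $G$ contains an abelian subvariety $A$ of dimension $d$ \cite{Ari60}. It acts on $Z$ with finite stabilizers. The pull-backs of $H$ under the orbit maps define an equivariant morphism from $Z$ to an ample component of $\Pic(A)$. Its Stein factorization is a flat equivariant map $\phi \colon Z \to A'$, where $A'$ is a quotient of $A$ by a finite subgroup scheme. The bundles $L_a$ with $a \in A$ come from $A'$, through an isogeny $A \to \Pic^0(A')$.

The bundles $R^i\phi_*\sExt^j_Y(E, E')$ are homogeneous. So $\Ext^*_Y(E, E' \otimes L_a) = 0$ for all but finitely many $a \in A$. By \eqref{eq:homog}, the orbits of $A$ in $M_b$ have dimension $d$ and meet the set in (a) in finitely many points. This set therefore has dimension at most $n - d \leq 1$.

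Call a sheaf $F$ on $Z$ \emph{invariant} if $(a^k)^*F \simeq F \otimes L_a$ for all $a \in A$. Such a sheaf is flat over $A'$. The bundles $R^i\phi_*(F \otimes H^m)$ are semi-homogeneous with $c_1/\mathrm{rk} = (km + 1)\theta$, for a fixed ample class $\theta$. If $C$ is a fiber of $\phi$, it follows that
\begin{equation*}
H^i(Z, F) = H^0(A', R^i\phi_*F), \qquad \chi(Z, F \otimes H^m) = \frac{\theta^d}{d!}\,(km + 1)^d\,\chi(C, F \otimes H^m).
\end{equation*}
If $d = n$, then $E$ has no higher cohomology, and by stability it has no invariant subsheaves other than $0$ and $E$. As $E \otimes L$ is a translate of $E$, this proves (b) and (c).

Let $d = n - 1$. Since $E$ is stable with $\chi(E) = 1$, every invariant subsheaf $F \neq E$ has $\chi(F) \leq 0$. The curve $C$ has $\omega_C \simeq \cO_C$ and $h^0(\cO_C) = 1$. So a non-zero ideal $I \subset \cO_C$ satisfies $h^0(I) \leq 1 \leq h^1(I)$. Thus $\chi(I) \leq 0$, with equality only for $I = \cO_C$. Consequently a subsheaf of a trivial bundle on $C$ has $\chi \leq 0$, and a numerically trivial line bundle on $C$ with a non-zero section is trivial.

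If $R^1\phi_*E \neq 0$, duality gives a non-zero map $E \to \phi^*R^1\phi_*E$. Its kernel and image are invariant, and both have $\chi \leq 0$. This contradicts $\chi(E) = 1$ and proves (b).

Let $F \subset E$ be the subsheaf generated as in (c). It satisfies the first formula of \eqref{eq:homog}, and $h^0(F) = 1$. If $F \neq E$, then $\chi(F) \leq 0$, so $H^1(C, F \otimes L) \neq 0$ for all $L \in \Pic^0(Z)$. But $F$ is a quotient of a finite sum of bundles $L_i^{-1}$. So every $L$ is isomorphic on $C$ to some $L_i$, and then $L \otimes L_i^{-1}$ comes from $A'$. This is impossible, since $\dim \Pic^0(Z) = n$.
\end{proof}

\subsection{The equivalence} \label{sec:equiv} --- We follow Bridgeland, King and Reid \cite{BKR01} and Bridgeland and Maciocia \cite{BM02}. Consider the perfect complex on $M \times M$ with fibers $R\Hom_Y(E, E')$. Off the diagonal it has amplitude $[1, 2n - 1]$, by stability and Serre duality. By the intersection theorem, every off-diagonal component of its support has dimension at least $2n + 2$. There are no such components over $B_0$. Over $B^\circ \setminus B_0$ the support has dimension at most $(n - 1) + n + 1$, by Lemma~\ref{lem:fibers}(a). So over $B^\circ$ the complex is supported on the diagonal.

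By \cite{BKR01}, Sections~5--7, or \cite{BM02}, Section~6, it follows that the part $M^\circ$ of $M$ over $B^\circ$ is smooth, with canonical bundle trivial locally over $B^\circ$, and that the universal sheaf defines an equivalence with $Y^\circ = \pi^{-1}(B^\circ)$. The birational map from $Y^\circ$ to $M^\circ$ is then an isomorphism in codimension $1$, and by \eqref{eq:star} it is an isomorphism. We obtain a sheaf $\cT$ on $Y^\circ \times_B Y^\circ$, flat over the first factor, which defines an autoequivalence of $D^b(Y^\circ)$.

Now fix $\xi$ as in Proposition~\ref{prop:fourier}, and work over $D_\xi = \Spf R_0[[s]]$. Lemma~\ref{lem:transport} gives a deformation $\sB^\circ$ of $Y^\circ$ and a flat lift $\sF$ of $\cT$, both trivial modulo $s$. We pass to the classical topology and extend first $\sB^\circ$, then $\sF$. Completed tensor products with $R_0$ are left out of the notation.

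\subsection{Lemma} \label{lem:algebroid} --- \textit{The deformation $\sB^\circ$ is the restriction of $\sB = \psi^*\sA$, for an isomorphism $\psi \colon D_\xi \to D_{\ell(\xi)}$ as in Section~\ref{sec:kernels}. The linear map $\ell$ does not depend on $\xi$.}

\begin{proof}
The restriction $\HH^2(Y) \to \HH^2(Y^\circ)$ is injective in either topology; for the summand $H^2(\cO)$, restrict further to the preimage of a line. Cap product with $\sigma^n$ identifies $\HH^2$ with $\HH_{2n - 2}$, and the equivalence preserves the line $\HH_{2n}(Y^\circ) = \bC\sigma^n$. The kernel of its inverse extends to a complex supported on $Y \times_B Y$, so its action on $\HH_*(Y^\circ)$ preserves the image of $\HH_*(Y)$. Hence it induces an automorphism $\ell$ of $\HH^2(Y)$. The bivector component of $\ell(\xi)$ is non-zero. Otherwise $\cO_y$ would deform along $\ell(\xi)$ and $W_y$ along $\xi$, so that $\xi \cdot v^n = 0$ and $q(x, v) = 0$.

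Since $\Def(Y)$ is smooth and bivector fields on $Y^\circ$ extend to $Y$, there is a deformation $\sB'$ of $Y$ with an equivalence $\iota$ between $\sB'|_{Y^\circ}$ and $\sB^\circ$ modulo $s^2$, under which their commutators agree modulo $s^3$. The leading term of these commutators is $s$ times a symplectic Poisson bracket. The Poincaré lemma, applied order by order, gives the usual two consequences. Locally $\iota$ lifts to an isomorphism of algebras. Locally an automorphism congruent to $1$ modulo $s^2$ is conjugation by an element congruent to $1$ modulo $s$, unique up to the center $R_0[[s]]$.

So the equivalences between $\sB'$ and $\sB^\circ$ which are the identity modulo $s$, and locally isomorphic to $\iota$ modulo $s^2$, form a gerbe on $Y^\circ$. Its band is the constant group $1 + sR_0[[s]]$, a product of copies of $\bC$. As $H^2(Y, \bC) = H^2(Y^\circ, \bC)$, this gerbe extends to $Y$. Twisting $\sB'$ by it gives an extension $\sB$ of $\sB^\circ$. The classifying map of $\sB$ agrees with $\ell$ modulo $s^2$, so it lifts to an isomorphism $D_\xi \to D_{\ell(\xi)}$.
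\end{proof}

Formal modules need not extend across a subset of codimension $2$. For flat line bundles they do, because the deformation turns $R\pi_*\cO_Y$ into the de Rham complex of $B$.

To make this precise, write $\xi = (\varpi, \kappa, \epsilon)$ according to the three summands of $\HH^2(Y)$. The class $\kappa$ defines a derivation $d_\kappa$ of degree $1$ of $R^\bullet\pi_*\cO_Y = \Omega^\bullet_B$. As $\Omega^1_B$ is simple and $\Hom(\Omega^1_B, \Omega^2_B) = 0$, we have $d_\kappa = \lambda d$ for a constant $\lambda$. This constant is the image of $\kappa$ in $H^1(\pi^*T_B) = \bC$, the obstruction to deforming $\pi$. Since $q(x, f) \neq 0$, the class $f$ does not stay of type $(1,1)$ along $\kappa$. Hence $\lambda \neq 0$, and for the tautological class $\lambda$ is a unit of $R_0$.

\subsection{Lemma} \label{lem:flat} --- {\it Consider a deformation of $Y$ over $R_0[[s]]$, trivial modulo $s$, for which $\lambda$ is a unit. Let $U \subset B$ be a ball and $U^\circ = U \cap B^\circ$.
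\begin{enumerate}
\item[(a)] For a closed form $\eta \in \Omega^1(U) = H^1(Y_U, \cO)$, the line bundle $\exp(\eta)$ on $Y_U$ has a flat lift.
\item[(b)] Let $L$ be a line bundle on $Y_U$ which is topologically trivial on the smooth fibers. Then every flat lift of $L$ over $U^\circ$ extends to $Y_U$.
\end{enumerate}}

\begin{proof}
A lift $\widetilde{L}$ of a line bundle $L$ modulo $s^2$ gives an extension $\sEnd(\widetilde{L})$ of $\cO$ by $\cO$. Its connecting map $d_1$ is the derivation defined by $\kappa + \varpi \lrcorner\, c_1(L)$. Here $c_1(L) \in H^1(\Omega^1)$. Let $j \geq 1$, and let $o \in H^2(\cO)$ be the obstruction to extending a lift modulo $s^{j + 1}$ by one order. Then $d_1o = 0$, because $o$ is the reduction of the obstruction in $H^2(\sEnd(\widetilde{L}))$ to extending it by two orders. Changing the lift by $s^j\theta$, with $\theta \in H^1(\cO)$, changes $o$ by $\pm d_1\theta$.

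(a) Over a small ball in $B_0$, the bundle $L = \exp(\eta)$ and all sections of $R^i\pi_*\cO_Y$ are represented by cocycles of functions pulled back from $B$. Such functions Poisson commute. So $\varpi \lrcorner\, c_1(L)^2 = 0$ and $d_1 = \lambda d$ there, and hence on all of $U$. Also $\epsilon$ vanishes on $Y_U$, as $H^0(\Omega^2_B) = 0$. The first obstruction $\epsilon + \kappa \lrcorner\, c_1(L) + \frac{1}{2}\varpi \lrcorner\, c_1(L)^2$ \cite{Tod09} therefore equals $\lambda d\eta = 0$. Each later obstruction is a closed $2$-form on $U$. It is exact, and we remove it by changing the previous order.

(b) Suppose that the lift has been extended modulo $s^j$, with $j \geq 1$. Since $H^2(Y_U, \cO) = \Omega^2(U)$ injects into $H^2(Y_{U^\circ}, \cO)$, the extension lifts modulo $s^{j + 1}$. Over $U^\circ$ it differs from the given lift by a class in
\begin{equation*}
H^1(Y_{U^\circ}, \cO) = \Omega^1(U) \oplus H^1(U^\circ, \cO).
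\end{equation*}
After changing the extension, this class is some $\theta \in H^1(U^\circ, \cO)$. The given lift continues to the next order, so $d_1\theta$ comes from $\Omega^2(U)$. By the Leray spectral sequence $d_1\theta = 0$. On $\pi_*\cO_Y$ we still have $d_1 = \lambda d$, because $L$ is translation invariant on the smooth fibers. Hence $d\theta = 0$ in $H^1(U^\circ, \Omega^1)$. Now $H^1(U^\circ, \bC) = 0$, and closed holomorphic $2$-forms on $U^\circ$ are exact by Hartogs' theorem. The Hodge-de Rham spectral sequence of $U^\circ$ then shows that $\theta = 0$.
\end{proof}

\subsection{Extending the kernel} --- Put $\sC = \sB^\op \boxtimes \sA$. Let $\Sigma$ be the part of $Y \times_B Y$ over $B \setminus B^\circ$. It has codimension at least $n + 2$ in $Y \times Y$, and $\sF$ is a coherent $\sC$-module on its complement.

We first produce sections of $\sF$. Let $\widetilde{L}$ be an $\sA$-module on $Y_U$ as in Lemma~\ref{lem:flat}(a). By Lemma~\ref{lem:fibers}(b), the direct image on the first factor of $\mathcal{H}om_\sA(\widetilde{L}, \sF)$ is a flat lift $\widetilde{L}'$ of a line bundle $L'$ on $Y_{U^\circ}$. This bundle is topologically trivial on the smooth fibers. It extends to $Y_U$, because $\cT$ has a coherent extension. The equivalence is linear over $B^\circ$ and takes the dual of $\widetilde{L}'$ to $\widetilde{L}$, so it identifies the direct images of their endomorphism sheaves. In particular $\lambda$ is a unit for $\sB$ as well, and $\widetilde{L}'$ extends to $Y_U$ by Lemma~\ref{lem:flat}(b). The evaluation maps $\widetilde{L}' \boxtimes \widetilde{L} \to \sF$ generate $\sF$ over $U^\circ$, by Lemma~\ref{lem:fibers}(c). Hence, for a small closed polydisc $\Delta$ around a point of $\Sigma$, the module $\sF$ is generated on $\Delta \setminus \Sigma$ by $Q = \Gamma(\Delta \setminus \Sigma, \sF)$.

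The sheaf $\cT$ is algebraic and pure, and $\Sigma$ has codimension at least $2$ in the closure of its support. So $\Gamma(\Delta \setminus \Sigma, \cT)$ is finite over the noetherian ring $\cO(\Delta)$ \cite{Ser66}. After the completed tensor product with $R_0$ it contains $Q/sQ$. Thus $Q$ is finite over $\sC(\Delta)$, and its generators define a surjection $\sC^a \to \sF$ on $\Delta \setminus \Sigma$. Since $Q$ has no $s$-torsion, every relation among the generators modulo $s$ lifts to a relation. These relations generate the kernel of the surjection modulo $s$, hence generate the kernel. The resulting presentation defines a coherent extension $\sG$ of $\sF$ near the given point, supported on $Y \times_B Y$.

Two such extensions map naturally to a third, built on a smaller polydisc, with kernels and cokernels supported on $\Sigma$. A coherent module supported on $\Sigma$ has $\sExt^i(-, \sC) = 0$ for $i < n + 2$, as one sees by reduction to $\cO_{Y \times Y}$. So the modules $\sExt^n(\sG, \sC)$ glue. Dualizing once more, we get a coherent $\sC$-module
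\begin{equation*}
\sK = \sExt^n\big(\sExt^n(\sG, \sC), \sC\big)
\end{equation*}
on $Y \times Y$. It is supported on $Y \times_B Y$, and it agrees with $\sF$ over $B_0$, where $\cT$ is Cohen-Macaulay.

\subsection{Proof of Proposition~\ref{prop:fourier}} --- The pair $(\psi, \sK)$ is a kernel, and $\Phi(\beta^n)$ is a non-zero multiple of $v^n$. The pairs $(y, y') \in \fg \times \fg$ with $\Phi \circ y = y' \circ \Phi$ form a Lie subalgebra. By \eqref{eq:inter} and its complex conjugate, it surjects onto both factors. It is not all of $\fg \times \fg$, since $\fg$ does not kill $v^n$. As $\fg$ is simple, it is the graph of an automorphism $\tau$, whose inverse extends $\ell$. Then $\tau$ respects the Hodge structure, it carries the stabilizer of $\bQ\beta^n$ to that of $\bQ v^n$, and $\Phi(\SH) = \SH$.

Let $\sK'$ be the cone of one of the two adjunction maps. It is a perfect complex over $\sA^\op \boxtimes \sA$, on $D_\xi$ or on $D_{\ell(\xi)}$, and it vanishes over $B_0 \times B_0$. Extend scalars from $R_0$ to an algebraic closure $k_0$ of its fraction field, as in Section~\ref{sec:nc}. The tautological class becomes general. The cohomology modules of $\sK'$ contain no graph in their support, so they are $s$-torsion by Proposition~\ref{prop:rigid}. Thus the perfect complex $R\Hom(\sK', \sK')$ of $R$-modules becomes zero over $k_0((s))$, and $\sK'$ is torsion. \qed

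\section{Proof of the theorem}

\subsection{An arithmetic group} \label{sec:arith} --- Put $N' = \NS(Y)_\bQ = N \oplus \bQ w$. Let $v$ and $v'$ be the vectors given by Proposition~\ref{prop:fourier} for the two fibrations. Let $U_v, U_{v'} \subset \SO(\widetilde{N}')$ be the unipotent radicals of the stabilizers of $\bQ v$ and $\bQ v'$. The elements $\exp(\tau e_y)$ with $y \in \NS(Y)$ form a lattice in $U_v$. Conjugating the kernel of the line bundle $y$ by Fourier kernels, we obtain a kernel of type $u = \exp(\tau e_y)$ from $\xi_x$ to $\xi_{ux}$, provided that neither $x$ nor $ux$ is orthogonal to $f$ or to $v$. The same holds for $U_{v'}$.

The four numbers $q(w, f)$, $q(w, v)$, $q(w, f')$ and $q(w, v')$ are non-zero. They stay non-zero when $w$ is moved by a sufficiently deep congruence subgroup of $\SO(\widetilde{N}')$. Intersect the two lattices with this subgroup, and let $\Gamma'$ be the group they generate. Then every $\gamma \in \Gamma'$ is the type of a kernel from $\xi_w$ to $\xi_{\gamma w}$.

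The group $\SO(\widetilde{N}')$ has $\bQ$-rank $2$, because $v$ and $\beta$ span an isotropic plane. As $q(v, v') \neq 0$, we can write its relative roots as $\pm\varepsilon_1 \pm \varepsilon_2$, $\pm\varepsilon_1$, $\pm\varepsilon_2$, so that those of $U_v$ and $U_{v'}$ are all but $\pm\varepsilon_2$. Taking commutators, we see that $\Gamma'$ contains a lattice in every root group. In a simple group of $\bQ$-rank at least $2$, lattices in two opposite maximal unipotent $\bQ$-subgroups of an arithmetic group generate a subgroup of finite index \cite{Rag92, Ven94}. So $\Gamma'$ is arithmetic. Passing to the stabilizer of $w$, we find an arithmetic subgroup $\Gamma \subset \SO(\widetilde{N})$ all of whose elements are types of kernels from $\xi_w$ to itself.

\subsection{Correspondences} \label{sec:corr} --- The direction $\xi_w$ is tangent to the locus of ordinary deformations of $Y$ in which $N$ stays algebraic. Let $S \subset D_{\xi_w} = \Spf R$ be the strict transform of this locus. Over $S$ we have a projective family. Its geometric generic fiber $V$ is a field extension of the generic fiber of the family in Lemma~\ref{lem:special}.

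Let $(\psi, \sK)$ be a kernel of type $\gamma \in \Gamma$ from $\xi_w$ to itself. Along $S$ the symplectic form lies in $N^\perp$, which $\gamma$ fixes. By (P2) and \eqref{eq:per}, the map $\psi$ is the identity on $S$. So $\sK$ restricts to a perfect complex on $V \times V$, and defines a correspondence $[\sK] \in \CH(V \times V)$.

The Kodaira-Spencer map of $D_{\xi_w}$ is an isomorphism at the generic point of $S$. Taylor expansion at this point therefore gives homomorphisms $R \to \bC[[u]]$ which induce deformations of $V$ with general first-order class. We can choose one which does not kill a given non-zero element of $R$. Pull back a perfect complex along it. The class of its restriction to $V \times V$ is the alternating sum of the classes of $\sG^i/u$, where $\sG^i$ is the $i$-th cohomology module modulo $u$-torsion. This has two consequences.

First, torsion complexes give the zero correspondence. So the pairs $([\sK], \gamma)$ form a subgroup $\widetilde{\Gamma} \subset \CH(V \times V)^\times \times \Gamma$, in which $[\sK]^{-1} = [\sK^\dagger]$.

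Second, if $\gamma = 1$, then $\psi = \id$ by \eqref{eq:per}. By Proposition~\ref{prop:rigid}, the class $[\sK]$ lies in the image of $\bZ[\Aut_0(V)]$. This image is an order in a semisimple algebra, on which the adjoint is the positive involution $g \mapsto g^{-1}$. Such an order has only finitely many unitary elements. We have proved that
\begin{equation} \label{eq:finite}
\widetilde{\Gamma} \to \Gamma \ \textit{ is surjective with finite kernel.}
\end{equation}

\subsection{Lemma} \label{lem:lie} --- \textit{There is a homomorphism of Lie algebras $\fg_N \to \CH(V \times V)$ which sends $e_x$ to $E_x = \Delta_*x$ for all $x \in N$, and whose image generates a finite-dimensional semisimple algebra.}

\begin{proof}
The argument is a variant of Serre's rigidity theorem for $\SL_2$ \cite{Ser70}, which does not apply directly since $\CH(V \times V)$ has infinite dimension.

For $x$ in a lattice of $N$, the line bundle $x$ gives the lift $\exp(E_x)$ of $\exp(e_x)$ to $\widetilde{\Gamma}$. Some element of $\Gamma$ takes $\beta$ to a vector which is not orthogonal to $\beta$. After changing the splitting of $\widetilde{N}$ by some $\exp(e_z)$ with $z \in N$, this vector is a multiple of $\alpha$. Let $e^-_y$, for $y \in N$, be the elements of degree $-2$ of $\fg_N$ for the new splitting. By conjugation we get commuting nilpotent correspondences $F_y$, linear in $y$, such that $\exp(F_y)$ lifts $\exp(e^-_y)$ for $y$ in a lattice.

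Let $P \subset N$ be an indefinite anisotropic plane. Then $q|_P$ is a multiple of the norm form of a real quadratic field $K$, whose conjugation we write as $a \mapsto a'$. The standard isogeny $\SL_2(K) \to \SO(\widetilde{P})$ takes the upper and lower unipotent matrices $u^+(a)$ and $u^-(b)$ to elements $\exp(e_x)$ and $\exp(e^-_y)$ with $x, y \in P$. For a suitable integer $m$ and $a, b \in m\cO_K$, their lifts are
\begin{equation*}
U^+(a) = \exp(aE_1 + a'E_2), \qquad U^-(b) = \exp(bF_1 + b'F_2),
\end{equation*}
with $E_i, F_i \in \CH(V \times V)_\bC$.

Fix $0 \neq b \in m\cO_K$. Let $t$ be a unit of norm $1$ with $t \equiv 1 \bmod mb$, and put $a = (t - 1)/b$. Multiplying out the matrices shows that
\begin{equation} \label{eq:bruhat}
\Theta(t) = U^-(-b/t)\,U^+(a)\,U^-(b)\,U^+(-a/t)
\end{equation}
lifts $\mathrm{diag}(t, t^{-1})$. Since $t' = t^{-1}$, both $\Theta(t)$ and its inverse are Laurent polynomials in $t$, and $\Theta(1) = 1$. There are infinitely many such $t$, and a Laurent polynomial which takes finitely many values on a Zariski dense set is constant. So \eqref{eq:finite} implies that $\Theta$ does not depend on $b$, and that $\Theta(t)U^\pm(c)\Theta(t)^{-1} = U^\pm(t^{\pm 2}c)$. Let $J$ be the derivative of $\Theta$ at $t = 1$. Then
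\begin{equation*}
[J, E_1] = 2E_1, \quad [J, E_2] = -2E_2, \quad [J, F_1] = -2F_1, \quad [J, F_2] = 2F_2.
\end{equation*}
Differentiating \eqref{eq:bruhat} at $t = 1$ gives
\begin{equation*}
J = bF_1 - b'F_2 + \big(\mathrm{Ad}\,U^-(-b) - 1\big)\Big(\frac{E_1}{b} - \frac{E_2}{b'}\Big).
\end{equation*}
The pairs $(b, b')$ are Zariski dense, so this is an identity in two independent variables. Its part of degree $0$ reads
\begin{equation*}
[E_1, F_2] = [E_2, F_1] = 0, \qquad J = [E_1, F_1] - [E_2, F_2].
\end{equation*}
Hence $(E_i, [E_i, F_i], F_i)$, for $i = 1, 2$, are two commuting $\mathfrak{sl}_2$-triples. In other words, the $E_x$ and $F_y$ with $x, y \in P$ satisfy all the relations of $\mathfrak{so}(\widetilde{P})$.

By the assumption on $N$, the pairs $(x, y)$ which span such a plane $P$ are Zariski dense in $N \times N$. So $[[E_x, F_y], E_x]$ and $[[E_x, F_y], F_y]$ are given for all $x, y$ by the same formulas as in $\fg_N$. By polarization, so are $[[E_x, F_y], E_z]$ and $[[E_x, F_y], F_z]$. The Lie algebra presented by these relations and $[E_x, E_z] = [F_y, F_z] = 0$ is a perfect central extension of the semisimple algebra $\fg_N$, hence equal to $\fg_N$. This gives the homomorphism. Its image is spanned by nilpotent elements, namely conjugates of the $E_x$. So the algebra it generates has finite dimension by the Poincaré-Birkhoff-Witt theorem, and is semisimple by Weyl's theorem.
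\end{proof}

\subsection{End of proof} --- Specialization of cycles is compatible with composition. Thus Lemma~\ref{lem:lie} holds with $X$ in place of $V$. It remains to make the action graded.

Write $\fh = \fh(X)$, and let $\mathfrak{U} \subset \CH(X \times X)$ be the semisimple algebra generated by $\fg_N$. Let $\mathfrak{U}_d$ be the eigenspace of $\mathrm{ad}\,h$ with eigenvalue $2d$. Left multiplication is a graded action of $\fg_N$ on the motive
\begin{equation*}
\fh' = \bigoplus_d \mathfrak{U}_d \otimes \fh(-d).
\end{equation*}
Multiplication $r \colon \fh' \to \fh$ has a $\mathfrak{U}$-linear section $i$, given by a separability idempotent of $\mathfrak{U}$. These are correspondences of mixed degree. Their homogeneous components $r_j$ and $i_j$ still commute with the $e_x$, which have degree $1$ on both sides, and $\sum r_{-j}i_j = \id$. So $\fh$, with the action of the $e_x$, is a direct summand of a finite sum $\fh''$ of Tate twists of $\fh'$. Let $p$ be the corresponding idempotent.

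Decompose $p = \sum p_k$ into eigenvectors of $\mathrm{ad}\,h$ with eigenvalue $k$. The $p_k$ are endomorphisms of $\fh''$ killed by all $\mathrm{ad}\,e_x$. By the representation theory of $\mathfrak{sl}_2$, we have $p_k = 0$ for $k < 0$, and $p_0$ is an idempotent which commutes with $\fg_N$. The endomorphism $pp_0 + (1 - p)(1 - p_0)$ is unipotent, commutes with the $e_x$, and conjugates $p_0$ to $p$. So the graded action of $\fg_N$ on the image of $p_0$ transfers to $\fh$, and $e_x$ acts there as $\Delta_*x$.

On cohomology this action preserves degrees in the expected way. For an ample class $x \in N$, the hard Lefschetz theorem forces every graded Jordan block of $e_x$ to be centered in degree $2n$. So $h$ acts on $H^i(X)$ as $i - 2n$. The dual Lefschetz operators are determined by $h$ and the $e_x$, so the action is the given one. This proves the theorem.

For the corollary, take for $N$ an anisotropic plane through $x$. It is allowed, since $b_2 \geq 5$ in both cases. As $x^{2n + 1} = 0$, the eigenvalues of the lift of $h$ are integers between $-2n$ and $2n$. Let $\fh^i(X)$ be the eigenspace for $i - 2n$. The Lefschetz isomorphisms are those of the $\mathfrak{sl}_2$-triple of $x$. \qed

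\subsection{Final remarks} \label{sec:final} --- (i) \ As in \cite{Obe21}, a lift of $\fg_N$ controls the subring of $\CH(X)$ generated by $N$. The class $[X]$ is a lowest weight vector, so this subring is an irreducible $\fg_N$-module and injects into cohomology. Apply this to the planes in $\NS(X)_\bQ$, and use the theorem of Rieß \cite{Rie16} when there is an isotropic class. Under Conjecture~2 and for $b_2 \geq 5$, one gets $x^{n + 1} = 0$ for all isotropic $x \in \NS(X)_\bC$, which is the weak splitting property of \cite{Bea07}.

(ii) \ Three cases of Conjecture~1 are left open: Picard number $1$, isotropic lattices of rank $2$, and the full algebra for maximal Picard number. In the first two there is no real quadratic field, and so no substitute for \eqref{eq:bruhat}. In the third there is no room for the class $w$, although the corollary still applies when $\rho \geq 3$.

(iii) \ We do not show that the decomposition is multiplicative, or that the Chern classes of $X$ lie in the expected summands. The tensor product does not deform in the noncommutative direction, so Proposition~\ref{prop:rigid} gives no information about it.

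\begin{thebibliography}{HMS09}

\bibitem[ABP13]{ABP13} D. Arinkin, J. Block and T. Pantev, \textit{$*$-quantizations of Fourier-Mukai transforms}. Geom. Funct. Anal. 23 (2013).

\bibitem[Ari60]{Ari60} S. Arima, \textit{Commutative group varieties}. J. Math. Soc. Japan 12 (1960).

\bibitem[Ari13]{Ari13} D. Arinkin, \textit{Autoduality of compactified Jacobians for curves with plane singularities}. J. Algebraic Geom. 22 (2013).

\bibitem[AV15]{AV15} E. Amerik and M. Verbitsky, \textit{Rational curves on hyperkähler manifolds}. Int. Math. Res. Not. (2015).

\bibitem[AV20]{AV20} E. Amerik and M. Verbitsky, \textit{Collections of orbits of hyperplane type in homogeneous spaces, homogeneous dynamics, and hyperkähler geometry}. Int. Math. Res. Not. (2020).

\bibitem[Bea07]{Bea07} A. Beauville, \textit{On the splitting of the Bloch-Beilinson filtration}. In: Algebraic cycles and motives, vol.~2, Cambridge Univ. Press, 2007.

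\bibitem[BK98]{BK98} S. Barannikov and M. Kontsevich, \textit{Frobenius manifolds and formality of Lie algebras of polyvector fields}. Int. Math. Res. Not. (1998).

\bibitem[BKR01]{BKR01} T. Bridgeland, A. King and M. Reid, \textit{The McKay correspondence as an equivalence of derived categories}. J. Amer. Math. Soc. 14 (2001).

\bibitem[BM02]{BM02} T. Bridgeland and A. Maciocia, \textit{Fourier-Mukai transforms for $K3$ and elliptic fibrations}. J. Algebraic Geom. 11 (2002).

\bibitem[BS94]{BS94} S. Bando and Y.-T. Siu, \textit{Stable sheaves and Einstein-Hermitian metrics}. In: Geometry and analysis on complex manifolds, World Scientific, 1994.

\bibitem[CM13]{CM13} F. Charles and E. Markman, \textit{The standard conjectures for holomorphic symplectic varieties deformation equivalent to Hilbert schemes of $K3$ surfaces}. Compos. Math. 149 (2013).

\bibitem[DM91]{DM91} C. Deninger and J. Murre, \textit{Motivic decomposition of abelian schemes and the Fourier transform}. J. Reine Angew. Math. 422 (1991).

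\bibitem[Get93]{Get93} E. Getzler, \textit{Cartan homotopy formulas and the Gauss-Manin connection in cyclic homology}. Israel Math. Conf. Proc. 7 (1993).

\bibitem[Goo85]{Goo85} T. Goodwillie, \textit{Cyclic homology, derivations, and the free loopspace}. Topology 24 (1985).

\bibitem[HL10]{HL10} D. Huybrechts and M. Lehn, \textit{The geometry of moduli spaces of sheaves}. Second edition, Cambridge Univ. Press, 2010.

\bibitem[HMS09]{HMS09} D. Huybrechts, E. Macrì and P. Stellari, \textit{Derived equivalences of $K3$ surfaces and orientation}. Duke Math. J. 149 (2009).

\bibitem[HS26]{HS26} M. Hartlieb and S. Shah, \textit{Equivalences via twisted hyperholomorphic sheaves from transverse Lagrangian fibrations}. arXiv:2608.13403.

\bibitem[Huy10]{Huy10} D. Huybrechts, \textit{Chow groups of $K3$ surfaces and spherical objects}. J. Eur. Math. Soc. 12 (2010).

\bibitem[KOS26]{KOS26} Y.-J. Kim, K. Oguiso and E. Shinder, \textit{Obstructions for codimension one multiple fibers of Lagrangian and Calabi-Yau fibrations}. arXiv:2608.10102.

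\bibitem[Kre22]{Kre22} A. Kretschmer, \textit{The Chow ring of hyperkähler varieties of $K3^{[2]}$-type via Lefschetz actions}. Math. Z. 300 (2022).

\bibitem[KS12]{KS12} M. Kashiwara and P. Schapira, \textit{Deformation quantization modules}. Astérisque 345 (2012).

\bibitem[Kün93]{Kun93} K. Künnemann, \textit{A Lefschetz decomposition for Chow motives of abelian schemes}. Invent. Math. 113 (1993).

\bibitem[LL97]{LL97} E. Looijenga and V. Lunts, \textit{A Lie algebra attached to a projective variety}. Invent. Math. 129 (1997).

\bibitem[Low05]{Low05} W. Lowen, \textit{Obstruction theory for objects in abelian and derived categories}. Comm. Algebra 33 (2005).

\bibitem[Mar11]{Mar11} E. Markman, \textit{A survey of Torelli and monodromy results for holomorphic-symplectic varieties}. In: Complex and differential geometry, Springer, 2011.

\bibitem[Mat05]{Mat05} D. Matsushita, \textit{Higher direct images of dualizing sheaves of Lagrangian fibrations}. Amer. J. Math. 127 (2005).

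\bibitem[MO22]{MO22} G. Mongardi and C. Onorati, \textit{Birational geometry of irreducible holomorphic symplectic tenfolds of O'Grady type}. Math. Z. 300 (2022).

\bibitem[MSY25]{MSY25} D. Maulik, J. Shen and Q. Yin, \textit{Perverse filtrations and Fourier transforms}. Acta Math. 234 (2025).

\bibitem[OAI26]{OAI26} OpenAI, \textit{The strong hyperkähler SYZ conjecture}, and \textit{Projective-space bases of Lagrangian fibrations}. Preprints, 2026, \texttt{github.com/openai/math}.

\bibitem[Obe21]{Obe21} G. Oberdieck, \textit{A Lie algebra action on the Chow ring of the Hilbert scheme of points of a $K3$ surface}. Comment. Math. Helv. 96 (2021).

\bibitem[Pri24]{Pri24} J. P. Pridham, \textit{Semiregularity as a consequence of Goodwillie's theorem}. Forum Math. Sigma 12 (2024).

\bibitem[Rag92]{Rag92} M. S. Raghunathan, \textit{A note on generators for arithmetic subgroups of algebraic groups}. Pacific J. Math. 152 (1992).

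\bibitem[Rie16]{Rie16} U. Rieß, \textit{On Beauville's conjectural weak splitting property}. Int. Math. Res. Not. (2016).

\bibitem[Ser66]{Ser66} J.-P. Serre, \textit{Prolongement de faisceaux analytiques cohérents}. Ann. Inst. Fourier 16 (1966).

\bibitem[Ser70]{Ser70} J.-P. Serre, \textit{Le problème des groupes de congruence pour $\SL_2$}. Ann. of Math. 92 (1970).

\bibitem[Tae23]{Tae23} L. Taelman, \textit{Derived equivalences of hyperkähler varieties}. Geom. Topol. 27 (2023).

\bibitem[Tod09]{Tod09} Y. Toda, \textit{Deformations and Fourier-Mukai transforms}. J. Differential Geom. 81 (2009).

\bibitem[Ven94]{Ven94} T. N. Venkataramana, \textit{On systems of generators of arithmetic subgroups of higher rank groups}. Pacific J. Math. 166 (1994).

\bibitem[Ver96]{Ver96} M. Verbitsky, \textit{Cohomology of compact hyperkähler manifolds and its applications}. Geom. Funct. Anal. 6 (1996).

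\bibitem[Yek15]{Yek15} A. Yekutieli, \textit{Twisted deformation quantization of algebraic varieties}. Adv. Math. 268 (2015).

\bibitem[Yin15]{Yin15} Q. Yin, \textit{Finite-dimensionality and cycles on powers of $K3$ surfaces}. Comment. Math. Helv. 90 (2015).

\end{thebibliography}

\end{document}
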